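\documentclass[10pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{rem}[equation]{Remark}
\numberwithin{equation}{section}

\newcommand{\cat}[1]{\operatorname{\mathsf{#1}}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\gl}{\operatorname{gl.dim}}
\newcommand{\pd}{\operatorname{pd}}
\newcommand{\HH}{\operatorname{H}}
\newcommand{\ten}{\otimes}
\newcommand{\lten}{\otimes^{\boldsymbol{L}}}
\newcommand{\R}{\boldsymbol{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Db}{\cat{D}^{\mathrm{b}}}

\title{Recollement and Global Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
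\subjclass[2020]{16E10, 16E35, 16G20, 18G80}

\begin{document}

\begin{abstract}
We study how large a finite global dimension can be.
First, over any field we construct monomial algebras $A_n$ ($n\geq 2$) which
all have the same quiver, with five vertices and ten arrows, and which satisfy
$n<\gl A_n\leq 2n$. Hence neither the dimension nor the global dimension of an
algebra of finite global dimension is bounded in terms of its quiver. This
answers questions of Happel and Zacharia.
Second, we realize an arbitrary bounded bimodule complex $X$ as a part of
the bimodule complex $\varDelta$ attached to the recollement of an idempotent,
in an algebra whose global dimension is finite exactly when $X$ is
nilpotent.
Finally, we obtain algebras of dimension at most $2^{32r}$ whose global
dimension is finite and exceeds a tower of $r-1$ twos. Thus Schofield's bound
for a finite global dimension in terms of the dimension grows faster than every
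iterated exponential function.
\end{abstract}

\maketitle

\setcounter{section}{-1}
\section{Introduction}\label{s0}

For Nakayama algebras and for quasi-hereditary algebras, a finite global
dimension is bounded in terms of the number of simple modules (\cite{Gu},
\cite{DR}). Green showed that this is false in general (\cite{Gr}, see also
\cite{Ha}), and Kirkman and Kuzmanovich showed that it remains false if the
Loewy length is bounded as well (\cite{KK}). In these examples the number of
arrows grows with the global dimension. On the other hand, Schofield proved
that the finite global dimensions of the $k$-algebras of dimension at most $n$
have a maximum $s_k(n)$ (\cite{Sc}). His proof is a noetherian argument and
gives no estimate. For a quiver $Q$ without loops, Happel and Zacharia
considered the suprema $d(Q)$ and $g(Q)$ of the dimensions and of the global
dimensions of all finite dimensional algebras of finite global dimension with
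quiver $Q$, and they asked whether these are finite (\cite{HZ}). As far as we
know, both questions have remained open, and no algebra was known whose global
dimension is finite and larger than its dimension. For monomial algebras there
is a linear bound in terms of the dimension (\cite{IZ}). In this paper, we show
that $d(Q)$ and $g(Q)$ can be infinite, and that $s_k(n)$ is not bounded by any
iterated exponential function. Both results hold over every field.

In Section \ref{s3} we use the bimodule complex $\varDelta_{\Lambda}(e)$ by which Miyachi
described the recollement defined by an idempotent $e$ of an algebra $\Lambda$
(\cite{Mi}). He uses the cohomology of such
complexes to construct tilting complexes. The construction of Section \ref{s2}
can also be described in terms of $\varDelta_{\Lambda}(e)$. We recall what is
needed in Section \ref{s1}.

In Section \ref{s2}, we pass from an algebra $A$ to an algebra $A^{+}$ with the
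same vertices. They are the two corners of one algebra $\Lambda$, whose two
complexes $\varDelta$ are a prescribed algebra $N$ and a semisimple algebra
(Lemma \ref{corners}). We bound the global dimension of $A^{+}$ from both
sides (Proposition \ref{estimate}). For a suitable choice of $N$, the passage
adds five arrows and turns five old arrows into paths of length two, and it can
be repeated forever (Lemma \ref{step}). We obtain $d(Q)=g(Q)=\infty$ for a
quiver with five vertices, and for all quivers without loops which contain it
(Theorem \ref{main1}, Corollary \ref{larger}).
In Section \ref{s3}, given a bounded complex $X$ of $B$-bimodules, we construct
an algebra $\Lambda$ for which $\varDelta_{\Lambda}(e)$ is an extension of $B$
by $X[1]$ (Lemma \ref{realize}). The global dimension of $\Lambda$ is then
governed by the tensor powers of $X$ (Theorem \ref{nilpotent}).
In Section \ref{s4}, we construct complexes $X$ from correspondences on a
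product of projective lines. They are nilpotent, but only after a very large
number of steps (Proposition \ref{complex}). This gives the lower bound for
$s_k(n)$ (Theorem \ref{main2}, Corollary \ref{schofield}).

Several ideas come from elsewhere. The algebra $A^{+}$ is a twisted tensor
product, and Orlov used such products to construct algebras of finite global
dimension (\cite{Or}). The Fibonacci pattern of Section \ref{s2} was suggested
by the infinite dimensional monomial algebras of Gateva-Ivanova and Fl\o ystad
(\cite{GF}). The relation between tensor powers of a bimodule and the global
dimension of a trivial extension is classical (\cite{PR}, \cite{MY}). To our
recollection, iterated derived tensor functors, and the storage of a complex in
a module over a linear quiver, also occur in the recent counterexample to the
finitistic dimension conjecture (\cite{OA}). That algebra necessarily has
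infinite global dimension, whereas we have to make all resolutions finite.
Nested counters, each checked by the preceding one, are a standard device in
complexity theory (e.g.\ \cite{BMOSW}).

\section{Basic Tools on Recollements}\label{s1}

Throughout this paper, $k$ is a field, $\ten=\ten_k$, and algebras are finite
dimensional $k$-algebras. Modules are finite dimensional right modules unless
otherwise stated, and paths are composed from left to right. We denote by
$\Lambda^{\circ}$ the opposite of an algebra $\Lambda$, by $\cat{D}(\Lambda)$
the unbounded derived category of all $\Lambda$-modules, and by $\Db(\Lambda)$
its full subcategory of complexes with finite dimensional total cohomology. A
complex is perfect if it is isomorphic in $\cat{D}(\Lambda)$ to a bounded
complex of finitely generated projective modules. If $\bar\Lambda$ is the
quotient of $\Lambda$ by its radical, then
\[
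\gl\Lambda=\pd_{\Lambda}\bar\Lambda
=\sup\{\,j \mid \Tor_j^{\Lambda}(\bar\Lambda,\bar\Lambda)\neq 0\,\}
=\gl\Lambda^{\circ}.
\]
This number is finite if and only if every object of $\Db(\Lambda)$ is perfect.

\begin{defn}
For an idempotent $e$ of $\Lambda$, the multiplication defines a triangle
\[
\xi_e:\qquad \Lambda e\lten_{e\Lambda e}e\Lambda\to\Lambda\to
\varDelta_{\Lambda}(e)\to\Lambda e\lten_{e\Lambda e}e\Lambda[1]
\]
in $\cat{D}(\Lambda^{\circ}\ten\Lambda)$. We denote by
$\cat{D}_{\Lambda/\Lambda e\Lambda}(\Lambda)$ the full subcategory of
$\cat{D}(\Lambda)$ of complexes whose cohomology is annihilated by $e$.
\end{defn}

\begin{prop}[\cite{Mi}, Proposition 2.17]\label{recoll}
There is a recollement
\[
\{\cat{D}_{\Lambda/\Lambda e\Lambda}(\Lambda),\ \cat{D}(\Lambda),\
\cat{D}(e\Lambda e)\}
\]
with $j_{!}=-\lten_{e\Lambda e}e\Lambda$, $j^{*}=-\ten_{\Lambda}\Lambda e$ and
$i^{*}=-\lten_{\Lambda}\varDelta_{\Lambda}(e)$. For $Y\in\cat{D}(\Lambda)$, the
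triangle $Y\lten_{\Lambda}\xi_e$ is the triangle
$j_{!}j^{*}Y\to Y\to i^{*}Y\to j_{!}j^{*}Y[1]$. In particular, for
$Z\in\cat{D}_{\Lambda/\Lambda e\Lambda}(\Lambda)$ the morphism $Y\to i^{*}Y$
induces an isomorphism
\[
\Hom_{\cat{D}(\Lambda)}(i^{*}Y,Z)\cong\Hom_{\cat{D}(\Lambda)}(Y,Z).
\]
\end{prop}

\begin{lem}\label{basic}
Let $f=1-e$ and $\varDelta=\varDelta_{\Lambda}(e)$. The following hold.
\begin{enumerate}
\item The complexes $e\varDelta$ and $\varDelta e$ are acyclic, and $f\xi_ef$
is a triangle
\[
f\Lambda e\lten_{e\Lambda e}e\Lambda f\to f\Lambda f\to f\varDelta f\to
f\Lambda e\lten_{e\Lambda e}e\Lambda f[1]
\]
of complexes of $f\Lambda f$-bimodules.
\item If $\gl e\Lambda e<\infty$, then $i^{*}$ sends perfect complexes of
$\Lambda$-modules to perfect complexes of $\Lambda$-modules.
\end{enumerate}
\end{lem}

\begin{proof}
1. The first morphism of $\xi_e$ becomes an isomorphism after multiplication by
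$e$ on either side. Multiplication by $f$ is exact.

2. If $Y$ is perfect, then $j^{*}Y\in\Db(e\Lambda e)$ is perfect. Since
$j_{!}(e\Lambda e)=e\Lambda$, so is $j_{!}j^{*}Y$, and hence so is $i^{*}Y$.
\end{proof}

\section{Recollement and Algebras with a Fixed Quiver}\label{s2}

Throughout this section, $S$ is a finite product of copies of $k$. By an
$S$-algebra we mean an algebra which contains $S$ as a subalgebra complementary
to its radical.

\begin{defn}\label{plus}
Let $A=S\oplus J$ and $N=S\oplus I$ be $S$-algebras with radicals $J$ and $I$.
An \emph{action} of $N$ on $J$ is a structure of $N$-$A$-bimodule on $J$ which
extends its structure of $S$-$A$-bimodule. We write it as
$(\nu,y)\mapsto\nu\cdot y$. Given an action, $J\ten_SN$ is an $N$-bimodule. We
define
\[
A^{+}=N\oplus(J\ten_SN),
\]
where the product of two elements of the second summand is
\[
(y\ten\nu)(y'\ten\nu')=y\,(\nu\cdot y')\ten\nu'.
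\]
\end{defn}

Since $N$ acts on $J$ by $A$-linear maps, this product is a homomorphism of
$N$-bimodules $(J\ten_SN)\ten_N(J\ten_SN)\to J\ten_SN$, and both bracketings of
a triple product are equal to $y(\nu\cdot y')(\nu'\cdot y'')\ten\nu''$. Hence
$A^{+}$ is an algebra. The ideal $J\ten_SN$ is nilpotent, because its $n$-th
power lies in $J^n\ten_SN$. Thus $A^{+}$ is an $S$-algebra with radical
$J^{+}=I\oplus(J\ten_SN)$. It contains $N$ and $A=S\oplus(J\ten1)$ as
subalgebras, and the multiplication $A\ten_SN\to A^{+}$ is bijective. In
particular, $A^{+}$ is a projective left $A$-module, and $J^{+}=J\oplus AI$. We
have $\nu y=\nu\cdot y$ for $\nu\in N$ and $y\in J$, so that $J$ is a left
ideal of $A^{+}$.

\begin{lem}\label{corners}
Consider the subalgebra and the idempotents
\[
\Lambda=\begin{pmatrix}A&A^{+}\\J&A^{+}\end{pmatrix},\qquad
e=\begin{pmatrix}1&0\\0&0\end{pmatrix},\qquad f=1-e
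\]
of the algebra of $2\times2$ matrices over $A^{+}$. The following hold.
\begin{enumerate}
\item $e\Lambda e=A$ and $\varDelta_{\Lambda}(e)\cong N$. The triangle
$f\xi_ef$ comes from the exact sequence of $A^{+}$-bimodules
\[
0\to J\ten_AA^{+}\to A^{+}\to N\to0 .
\]
\item $f\Lambda f=A^{+}$ and $\varDelta_{\Lambda}(f)\cong S$.
\end{enumerate}
\end{lem}

\begin{proof}
Since $J$ is a left ideal of $A^{+}$ and an ideal of $A$, $\Lambda$ is a
subalgebra. We have
$f\Lambda e\lten_{A}e\Lambda f=J\lten_AA^{+}\cong J\ten_SN$, and the
multiplication is the inclusion of this ideal in $A^{+}$. Similarly
$e\Lambda f\lten_{A^{+}}f\Lambda e\cong J$, and the multiplication is the
inclusion of $J$ in $A$. Now apply Lemma \ref{basic}, 1.
\end{proof}

Thus $\cat{D}(A^{+})$ is obtained from $\cat{D}(A)$ by gluing on the vertices
of $N$ and then removing the same number of vertices.

\begin{prop}\label{estimate}
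Under the condition of Definition \ref{plus}, assume that $t=\gl A$ is finite.
The following hold.
\begin{enumerate}
\item $\gl A^{+}\leq t+\gl N$.
\item Assume that $t\geq1$, that $\gl N\leq2$, that $I^2\cdot J=0$, and that no
non-zero projective left $N$-module is annihilated by $I^2$. Then
$\gl A^{+}\geq t+1$.
\end{enumerate}
\end{prop}

\begin{proof}
1. If $J=0$, then $A^{+}=N$. Otherwise $\pd_AJ=t-1$. The functor
$-\ten_AA^{+}$ is exact and preserves projective modules, so that
$\pd_{A^{+}}N\leq t$ by Lemma \ref{corners}, 1. Therefore every $N$-module has
projective dimension at most $t+\gl N$ over $A^{+}$. All simple
$A^{+}$-modules are $N$-modules.

2. Let $Y=N\lten_{A^{+}}S$, a complex of left $N$-modules. We regard the
sequence of Lemma \ref{corners}, 1 as a sequence of $N$-$A^{+}$-bimodules, and
apply $-\lten_{A^{+}}S$. We get a triangle of complexes of left $N$-modules
\[
J\lten_AS\to S\to Y\to J\lten_AS[1].
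\]
The induced map $J\ten_AS\to S$ is zero. Hence we have an isomorphism of left
$N$-modules
\[
\HH^{-t}(Y)\cong\Tor^A_{t-1}(J,S).
\]
This module is annihilated by $I^2$, because $J$ is. It is non-zero, because it
is isomorphic to $\Tor_t^A(S,S)$ as a vector space.

Suppose that $\gl A^{+}\leq t$. Then $S\lten_NY\cong S\lten_{A^{+}}S$ has no
cohomology in degrees less than $-t$. So the minimal projective resolution of
$Y$ over $N$ has the form $0\to P^{-t}\to\cdots\to P^{0}\to0$. Then
$\HH^{-t}(Y)$ is the kernel of the homomorphism $P^{-t}\to P^{-t+1}$ of
projective modules. It is projective, because $\gl N\leq 2$. This is a
contradiction.
\end{proof}

From now on until Theorem \ref{main1}, let
$S=\prod_{i\in\mathbb{Z}/5}k\eps_i$. An element $x$ of an $S$-algebra has
\emph{degree} $d\in\mathbb{Z}/5$ if $\eps_ix=x\eps_{i+d}$ for all $i$. In the
opposite algebra it then has degree $-d$.

\begin{defn}
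For $0\neq d\in\mathbb{Z}/5$, consider the cyclic quiver with vertex set
$\mathbb{Z}/5$ and arrows $i\to i+d$. Let $b$ be the sum of its arrows, and let
$N_d$ be its path algebra modulo the single path $\eps_0b^3$.
\end{defn}

\begin{lem}\label{cycle}
$N=N_d$ is a finite dimensional $S$-algebra with radical $I=Nb$, and the
following hold.
\begin{enumerate}
\item $\gl N=2$.
\item No non-zero projective left $N$-module is annihilated by $I^2$, and
$\dim_k\eps_iN\geq3$ for all $i$.
\item If $\nu\in N$ and $\nu b=0$, then $\nu\in I^2$.
\end{enumerate}
\end{lem}

\begin{proof}
Every path of length $7$ contains $\eps_0b^3$, so that $N$ is finite
dimensional. Left multiplication by $\eps_ib$ is a surjection
$\eps_{i+d}N\to\eps_iI$. It is bijective for $i\neq0$. For $i=0$ its kernel is
$\eps_db^2N$, which is isomorphic to $\eps_{3d}N$ because $d,2d\neq0$. This
proves 1. Since $N$ is graded by the length of paths and all paths of length at
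most two are non-zero, we have 2 and 3.
\end{proof}

\begin{defn}\label{triple}
Let $0\neq\alpha\in\mathbb{Z}/5$. A \emph{triple of degree $\alpha$} consists
of an $S$-algebra $A$ with radical $J$, and elements $a,h\in J$ of degrees
$\alpha$ and $3\alpha$ respectively, such that
\begin{enumerate}
\item[(a)] $J=aA\oplus hA$,
\item[(b)] if $w\in A$ and $aw=0$, then $hw=0$,
\item[(c)] the non-zero members of the family $(\eps_iw)$, where
$i\in\mathbb{Z}/5$ and $w$ runs through all words in two letters evaluated at
$a$ and $h$, are linearly independent.
\end{enumerate}
We allow $a$ and $h$ to be zero.
\end{defn}

By (a), the algebra $A$ is generated by $S$, $a$ and $h$. Hence we also have
$J=Aa+Ah$.

\begin{lem}\label{step}
Let $(A,a,h)$ be a triple of degree $\alpha$, and let $N=N_{2\alpha}$. The
following hold.
\begin{enumerate}
\item There is an action of $N$ on $J$ such that $b\cdot a=h$ and $b\cdot h=0$.
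It satisfies $I^2\cdot J=0$.
\item $((A^{+})^{\circ},b,a)$ is a triple of degree $3\alpha$.
\end{enumerate}
\end{lem}

\begin{proof}
1. By (a) and (b), the formula $\varphi(aw+hw')=hw$ defines an endomorphism
$\varphi$ of the right $A$-module $J$, and $\varphi^2=0$. We have
\[
\varphi(\eps_{i+2\alpha}aw)=\varphi(a\eps_{i+3\alpha}w)=h\eps_{i+3\alpha}w
=\eps_i\varphi(aw),
\]
and $\varphi$ vanishes on $hA$, which is stable under $S$. Therefore
$b\mapsto\varphi$ defines an action of the path algebra, under which all paths
of length two act as zero.

2. In $(A^{+})^{\circ}$, the elements $b$ and $a$ have degrees
$-2\alpha=3\alpha$ and $-\alpha=3\cdot3\alpha$. We check the left-hand versions
of (a), (b) and (c) in $A^{+}$, where $ba=h$ and $b^2a=0$.

(a) We have $A^{+}b=ANb=AI$ and $A^{+}a=ANa=Aa+Ah=J$. Hence
$J^{+}=A^{+}b\oplus A^{+}a$.

(b) Let $w\in A^{+}=A\ten_SN$ with $wb=0$. Since $A\ten_S-$ is exact, Lemma
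\ref{cycle}, 3 gives $w\in AI^2$. Hence $wa=0$.

(c) A word in $a$ and $b$ which contains $bba$ is zero in $A^{+}$. Any other
word is uniquely of the form $wb^m$, where $w$ is a word in $a$ and $ba=h$. If
$w$ has degree $d$, then $\eps_iwb^m$ corresponds to
$\eps_iw\ten\eps_{i+d}b^m\in A\ten_SN$. The non-zero elements of this form are
linearly independent, by (c) for $A$ and because the non-zero paths form a
basis of $N$.
\end{proof}

\begin{thm}\label{main1}
Let $k$ be any field, and let $Q$ be the quiver with vertex set $\mathbb{Z}/5$
and arrows $i\to i+1$, $i\to i+3$ for all $i$. For every $n\geq2$ there is a
finite dimensional monomial $k$-algebra $A_n$ with quiver $Q$ such that
\[
n+1\leq\gl A_n\leq2n,\qquad \dim_kA_n\geq5\cdot3^n .
\]
In particular, $d(Q)=g(Q)=\infty$.
\end{thm}

\begin{proof}
We start with the triple $(A_0,a_0,h_0)=(S,0,0)$ of degree $1$. Applying Lemma
\ref{step} repeatedly, we get triples $(A_n,a_n,h_n)$ of degree $3^n$, with
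$A_{n+1}=(A_n^{+})^{\circ}$ and $h_{n+1}=a_n$.

We have $A_1=N_2^{\circ}$, so that $\gl A_1=2$. By Lemmas \ref{cycle} and
\ref{step}, both parts of Proposition \ref{estimate} apply to $A_n$ for
$n\geq1$. Hence
\[
\gl A_n+1\leq\gl A_{n+1}\leq\gl A_n+2 .
\]
Since $A^{+}\cong A\ten_SN$, Lemma \ref{cycle}, 2 gives
$\dim_kA_{n+1}\geq3\dim_kA_n$. This proves the inequalities.

For $n\geq1$, the element $a_n$ is the generator $b$ of a subalgebra
$N_d^{\circ}$ of $A_n$, and so $\eps_ia_n\neq0$ for all $i$. Now let $n\geq2$
and $\alpha=3^n$. Then also $\eps_ih_n=\eps_ia_{n-1}\neq0$. By (a), the radical
$J$ of $A_n$ is the direct sum of the ten non-zero modules $\eps_ia_nA_n$ and
$\eps_ih_nA_n$, each of which is a quotient of an indecomposable projective
module. Therefore the elements $\eps_ia_n$ and $\eps_ih_n$ form a basis of
$J/J^2$. The quiver of $A_n$ thus has the arrows $i\to i+\alpha$ and
$i\to i+3\alpha$, and multiplication by $\alpha$ identifies $Q$ with it. By
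(c), the algebra $A_n$ is monomial.
\end{proof}

\begin{cor}\label{larger}
Let $Q'$ be a finite quiver without loops which contains $Q$ as a subquiver,
not necessarily full. Then $d(Q')=g(Q')=\infty$.
\end{cor}

\begin{proof}
We add the missing vertices by taking the product of $A_n$ with copies of $k$.
It remains to add one arrow $\gamma:i\to j$, $i\neq j$, to an $S$-algebra $A$
of finite global dimension, where $S$ now has any number of factors. Let
$N=S\oplus k\gamma$, which is hereditary, and let $\gamma$ act on $J$ as zero.
Then $\gl A^{+}<\infty$ by Proposition \ref{estimate}, 1. We have
$(J^{+})^2=J^2\oplus JI$, so that the quiver of $A^{+}$ is that of $A$ together
with $\gamma$. Moreover $AI$ is an ideal of $A^{+}$ complementary to the
subalgebra $A$. Hence $\Tor^A(S,S)$ is a direct summand of $\Tor^{A^{+}}(S,S)$,
and neither the dimension nor the global dimension has decreased.
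\end{proof}

\begin{rem}
For $1\leq j\leq n-2$, the element $a_j$ of $A_n$ is a product of $a_{j+1}$ and
$a_{j+2}$. So the $a_j$ are sums of paths whose lengths are Fibonacci numbers.
Up to a unit, their degrees in $A_n$ are the Lucas numbers
$1,3,4,7,11,\ldots$ modulo $5$. None of these is zero, and so none of the paths
is closed. This is the reason for taking five vertices.
\end{rem}

\section{Recollement and Nilpotent Bimodule Complexes}\label{s3}

Throughout this section, $B$ is an algebra of finite global dimension, and
\[
X:\quad X^{-l}\to\cdots\to X^{-1}\to X^{0}
\]
is a complex of finite dimensional $B$-bimodules. We write
$X^{(n)}=X\lten_B\cdots\lten_BX$ for its $n$-th derived tensor power, and call
$X$ \emph{nilpotent} if $X^{(n)}$ is acyclic for some $n$.

\begin{defn}\label{lambda}
Let $C$ be the path algebra of the quiver $l\to\cdots\to1\to0$ modulo all paths
of length two, with primitive idempotents $c_0,\ldots,c_l$. Let $B'=B\ten C$.
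We regard $U=\bigoplus_iX^{-i}$ as a $B$-$B'$-bimodule, where $Uc_i=X^{-i}$ and
the arrows act by the differential of $X$. Let $k_0$ be the simple left
$C$-module at the vertex $0$, and let $W=B\ten k_0$, a $B'$-$B$-bimodule. We
define
\[
\Lambda=\Lambda(X)=\begin{pmatrix}B&U\\W&B'\end{pmatrix},\qquad UW=0,\quad WU=0 .
\]
Let $f$ and $e$ be the identity elements of $B$ and $B'$, respectively.
\end{defn}

The algebra $e\Lambda e=B'$ is a triangular matrix algebra with diagonal
entries $B$, and so it has finite global dimension. The ideal $U\oplus W$ has
square zero, with quotient $B\times B'$. By means of this quotient we regard
complexes of $B$-modules and of $B'$-modules as complexes of
$\Lambda$-modules. We have $\Lambda/\Lambda e\Lambda=B$ and
\begin{equation}\label{dim}
\dim_k\Lambda=(2l+3)\dim_kB+\textstyle\sum_i\dim_kX^{-i}.
\end{equation}

\begin{lem}\label{realize}
There is a triangle
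\[
X[1]\to f\varDelta_{\Lambda}(e)\to B\to X[2]
\]
in $\cat{D}(B^{\circ}\ten\Lambda)$, such that the composite
$f\Lambda\to f\varDelta_{\Lambda}(e)\to B$ is the projection.
\end{lem}

\begin{proof}
Right multiplication by the arrows gives a projective resolution
\[
0\to Cc_l\to\cdots\to Cc_1\to Cc_0\to k_0\to0 .
\]
Tensoring it with $B$, we get a resolution of $W$ by $B'$-$B$-bimodules which
are projective over $B'$. Applying $U\ten_{B'}-$ to this resolution gives $X$.
Hence $U\lten_{B'}W\cong X$ as complexes of $B$-bimodules.

We have exact sequences
\begin{equation}\label{seqs}
0\to W\to e\Lambda\to B'\to0,\qquad 0\to U\to f\Lambda\to B\to0
\end{equation}
of $B'$-$\Lambda$-bimodules and of $B$-$\Lambda$-bimodules, respectively. Since
$UW=0$, the first morphism of $f\xi_e$ is the composite
\[
U\lten_{B'}e\Lambda\to U\lten_{B'}B'=U\to f\Lambda .
\]
By \eqref{seqs}, the two morphisms in this composite have the cones
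$U\lten_{B'}W[1]$ and $B$. The octahedral axiom gives the triangle.
\end{proof}

\begin{prop}\label{shift}
For $M,M'\in\Db(B)$, the following hold.
\begin{enumerate}
\item $M$ is perfect over $\Lambda$ if and only if $M\lten_BX$ is perfect over
$\Lambda$.
\item There is an exact sequence
\[
0\to\Hom_{\cat{D}(\Lambda)}(M\lten_BX[2],M')\to\Hom_{\cat{D}(\Lambda)}(M,M')
\to\Hom_{\cat{D}(B)}(M,M')\to0 .
\]
\end{enumerate}
\end{prop}

\begin{proof}
Let $\widetilde M=M\lten_Bf\Lambda$. By Proposition \ref{recoll},
$i^{*}\widetilde M\cong M\lten_Bf\varDelta_{\Lambda}(e)$. Hence Lemma
\ref{realize} gives a triangle in $\cat{D}(\Lambda)$:
\begin{equation}\label{tri}
M\lten_BX[1]\to i^{*}\widetilde M\to M\to M\lten_BX[2].
\end{equation}

1. Since $M$ is perfect over $B$, $\widetilde M$ is perfect over $\Lambda$. By
Lemma \ref{basic}, 2, so is $i^{*}\widetilde M$. The statement follows from
\eqref{tri}.

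2. Since $M'e=0$, Proposition \ref{recoll} and adjunction give
\[
\Hom_{\cat{D}(\Lambda)}(i^{*}\widetilde M,M')\cong
\Hom_{\cat{D}(\Lambda)}(\widetilde M,M')\cong\Hom_{\cat{D}(B)}(M,M').
\]
Under these isomorphisms, the map induced by $i^{*}\widetilde M\to M$ is the
restriction to $B=f\Lambda f$. It is surjective, because the inflation along
$\Lambda\to B$ is a section. This holds for all translations of $M'$. Hence the
long exact sequence of \eqref{tri} breaks up into the stated short exact
sequences.
\end{proof}

\begin{thm}\label{nilpotent}
For $\Lambda=\Lambda(X)$, the following hold.
\begin{enumerate}
\item If $X^{(n)}$ is not acyclic, then $\gl\Lambda\geq2n$.
\item $\gl\Lambda<\infty$ if and only if $X$ is nilpotent.
\end{enumerate}
\end{thm}

\begin{proof}
1. Let $H=\HH^{-s}(X^{(n)})$ be the highest non-zero cohomology, as a right
$B$-module. Then $s\geq0$, and $\Hom_{\cat{D}(B)}(X^{(n)}[2n],M')\neq0$ for
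$M'=H[2n+s]$. By Proposition \ref{shift}, 2, the group
$\Hom_{\cat{D}(\Lambda)}(X^{(n)}[2n],M')$ is non-zero. Applying the same
statement $n$ times, we embed this group in
$\Hom_{\cat{D}(\Lambda)}(B,M')=\Ext^{2n+s}_{\Lambda}(B,H)$.

2. The condition is necessary by 1. Assume that $X$ is nilpotent. For
$M\in\Db(B)$ we have $M\lten_BX^{(n)}=0$ for large $n$, so that $M$ is perfect
over $\Lambda$ by Proposition \ref{shift}, 1. For a $B'$-module $L$, the first
sequence of \eqref{seqs} gives a triangle
\[
L\lten_{B'}W\to L\lten_{B'}e\Lambda\to L\to L\lten_{B'}W[1].
\]
Since $\gl B'<\infty$, the second term is perfect over $\Lambda$, and the first
term lies in $\Db(B)$. Hence $L$ is perfect over $\Lambda$. Every simple
$\Lambda$-module is a $B$-module or a $B'$-module, and so
$\gl\Lambda<\infty$.
\end{proof}

\section{Nilpotent Complexes from Products of Projective Lines}\label{s4}

Throughout this section, $r\geq1$ and $m=4r$. We fix a prime $p\in\{3,5\}$
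different from the characteristic of $k$, and put
$\phi(z)=1+z+\cdots+z^{p-1}$. The roots of $\phi$ are the elements of order $p$
of $\bar k^{\times}$, where $\bar k$ is an algebraic closure of $k$. We define
\[
\tau_0=0,\qquad\tau_{i}=2^{\tau_{i-1}}\quad(i\geq1),
\]
so that $\tau_r$ is a tower of $r-1$ twos.

Let $Y=(\mathbb{P}^1_k)^{m}$, with coordinates $t_j,x_j,y_j,z_j$
($1\leq j\leq r$). On $Y\times Y$ we mark the coordinates of the second factor
with a prime. In the following definition, $x_i$ is a counter with base $t_i$.
The coordinates $y_i$ and $z_i$ serve to check that it stays in a bounded
range.

\begin{defn}\label{steps}
For $1\leq i\leq r$ and $\beta\in\{0,1\}$, consider the following $m+2$
equations on $Y\times Y$: the two \emph{tests}
\[
y_i=x_i,\qquad\phi(z_i)=0,
\]
the equations $t'_j=t_j$ for all $j$, and
\[
\begin{array}{llll}
x_j'=1, & y_j'=1, & z_j'=t_j & \quad\text{for } j<i,\\
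x_j'=t_jx_j, & y_j'=1, & z_j'=t_j & \quad\text{for } j=i,\\
x_j'=x_j, & y_j'=y_j^2t_j^{\beta}, & z_j'=z_j^{p} & \quad\text{for } j=i+1\leq r,\\
x_j'=x_j, & y_j'=y_j, & z_j'=z_j & \quad\text{for } j>i+1 .
\end{array}
\]
We read each of them as a multihomogeneous equation, of the least possible
degree in each coordinate. A pair $(P,P')$ of $\bar k$-points of $Y$ which
satisfies them is a \emph{step} with \emph{label} $(i,\beta)$, and $i$ is its
\emph{type}. A \emph{run} of length $n$ is a sequence $P_0,\ldots,P_n$ together
with $n$ labels, such that $(P_{s-1},P_s)$ is a step with the $s$-th label.
\end{defn}

Each equation other than the tests determines its primed coordinate, with the
possible exception of $x_j'=t_jx_j$ and $y_j'=y_j^2t_j$. These two determine
their primed coordinates whenever $t_j\in\bar k^{\times}$. The coordinates
$t_j$ are constant along a run.

\begin{lem}\label{short}
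The lengths of all runs are bounded.
\end{lem}

\begin{proof}
Put $\mu_0=0$ and $\mu_i=2^{\mu_{i-1}}+1$. We show by induction on $i$ that a
run whose steps have types at most $i$ contains at most $\mu_i$ steps of type
$i$. This is trivial for $i=0$. Let $i\geq1$ and $t=t_i$. We may assume that
there are at least two steps of type $i$.

Consider two consecutive steps of type $i$, and let $l$ be the number of steps
of type $i-1$ between them. Then $l\leq\mu_{i-1}$ by induction. After the first
of the two steps we have $y_i=1$ and $z_i=t$. Steps of type less than $i-1$ do
not change $x_i$, $y_i$ and $z_i$. Hence $z_i=t^{p^l}$ at the beginning of the
second step. By the test $\phi(z_i)=0$, the point $t$ lies in
$\bar k^{\times}$ and has order exactly $p^{l+1}$. In particular, $l$ does not
depend on the pair of steps.

Each step of type $i-1$ replaces $y_i$ by $y_i^2$ or by $y_i^2t$. By the test
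$y_i=x_i$, at the beginning of the second step we therefore have
\[
x_i=t^{n},\qquad 0\leq n<2^{l}.
\]
Let $n_2,n_3,\ldots$ be these exponents for the second, third, \dots\ step of
type $i$ of the run. A step of type $i$ multiplies $x_i$ by $t$, and steps of
smaller type do not change it. Hence $n_{s+1}\equiv n_s+1$ modulo $p^{l+1}$.
Since $2^l<p^{l+1}$, we get $n_{s+1}=n_s+1$. So there are at most
$2^l+1\leq\mu_i$ steps of type $i$.

Now put $\lambda_0=0$ and $\lambda_i=\mu_i+(\mu_i+1)\lambda_{i-1}$. By
induction, a run whose steps have types at most $i$ has length at most
$\lambda_i$.
\end{proof}

\begin{lem}\label{long}
There is a run of length at least $\tau_r$ along which $t_j\in\bar k^{\times}$
for all $j$.
\end{lem}

\begin{proof}
Choose $\zeta_j\in\bar k^{\times}$ of order $p^{\tau_{j-1}+1}$. We call a point
\emph{$i$-fresh} if $t_j=\zeta_j$ for all $j$, and if $x_j=y_j=1$ and
$z_j=\zeta_j$ for $j\leq i$. We prove the following by induction on $i$. For
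every $i$-fresh point $P$ and all $\beta_1,\ldots,\beta_{\tau_i}\in\{0,1\}$,
there is a run from $P$ whose steps have types at most $i$, and whose steps of
type $i$ have the labels $(i,\beta_1),\ldots,(i,\beta_{\tau_i})$ in this order.

For $i=0$ we take the empty run. Let $i\geq1$ and
$0\leq n<\tau_i=2^{\tau_{i-1}}$. Suppose that after $n$ steps of type $i$ we
have reached an $(i-1)$-fresh point with
\[
x_i=\zeta_i^{\,n},\qquad y_i=1,\qquad z_i=\zeta_i .
\]
This is the case for $n=0$. We apply the induction hypothesis to the
$\tau_{i-1}$ binary digits of $n$, beginning with the highest. At the end of
the resulting run we have $x_i=y_i=\zeta_i^{\,n}$, and
$z_i=\zeta_i^{\,p^{\tau_{i-1}}}$ has order $p$. Both tests of type $i$ are
satisfied. The step with label $(i,\beta_{n+1})$ leads to an $(i-1)$-fresh
point with $x_i=\zeta_i^{\,n+1}$, $y_i=1$ and $z_i=\zeta_i$. This completes the
induction, and the case $i=r$ is the statement.
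\end{proof}

We now translate runs into tensor powers. The vector bundle
\[
T=\bigoplus_{\delta\in\{0,1\}^m}\mathcal{O}_Y(\delta)
\]
is a tilting bundle, and $\R\Hom(T,-)$ is an equivalence from the bounded
derived category of coherent sheaves on $Y$ to $\Db(B)$, where $B=\End(T)$
(\cite{Be}, \cite{Bo}). The algebra $B$ is the $m$-th tensor power of the
Kronecker algebra. It has dimension $4^m$ and finite global dimension.

\begin{defn}\label{kernel}
For a label $\omega$, the equations of Definition \ref{steps} are sections
$\sigma_s$ of line bundles $L_s$ on $Y\times Y$ ($1\leq s\leq m+2$). Let
\[
K_{\omega}=\bigotimes_{s=1}^{m+2}
\bigl(\mathcal{O}\xrightarrow{\ \sigma_s\ }L_s\bigr),\qquad
K=\bigoplus_{\omega}K_{\omega},
\]
where each factor is placed in degrees $-1$ and $0$. Thus $K_{\omega}$ is a
Koszul complex twisted by a line bundle. Let $q_1,q_2:Y\times Y\to Y$ be the
projections. We define the complex of $B$-bimodules
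\[
X=\Hom_{Y\times Y}(q_2^{*}T,\ q_1^{*}T\ten K),
\]
where $\Hom$ is taken term by term. It is concentrated in degrees
$-(m+2),\ldots,0$.
\end{defn}

\begin{prop}\label{complex}
The following hold.
\begin{enumerate}
\item $X$ is nilpotent.
\item $X^{(\tau_r)}$ is not acyclic.
\item $\sum_i\dim_kX^{-i}\leq2m\cdot112^m$.
\end{enumerate}
\end{prop}

\begin{proof}
The terms of $K_{\omega}$ are direct sums of tensor products of some of the
$L_s$, and there are $2^{m+2}$ such products in total. By inspection of the
equations, each product has degree between $0$ and $5$ in every unprimed
coordinate, and degree $0$ or $1$ in every primed coordinate. Hence the terms
of $q_2^{*}T^{\vee}\ten q_1^{*}T\ten K$ are direct sums of line bundles whose
degrees lie between $0$ and $6$ in the unprimed coordinates, and between $-1$
and $1$ in the primed coordinates. These line bundles have no higher
cohomology, and their spaces of sections have dimension at most $7^m\cdot2^m$.
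Their total number is $2r\cdot2^{m+2}\cdot4^m$. This proves 3.

The construction of $X$ and of its derived tensor powers commutes with
extension of the field. So for 1 and 2 we may assume that $k=\bar k$. Consider
the functors
\[
\Phi_{\omega}=\R q_{2*}(q_1^{*}(-)\ten K_{\omega}),\qquad
\Phi=\bigoplus_{\omega}\Phi_{\omega}.
\]
Let $M$ be a bounded complex of finitely generated projective $B$-modules. Then
$M\ten_BT$ is a complex of direct summands of sums of copies of $T$, and it
corresponds to $M$ under $\R\Hom(T,-)$. By the vanishing of higher cohomology,
we have
\[
\begin{aligned}
\R\Hom(T,\Phi(M\ten_BT))
&\cong\R\Hom(q_2^{*}T,\ q_1^{*}(M\ten_BT)\ten K)\\
&\cong\Hom(q_2^{*}T,\ q_1^{*}(M\ten_BT)\ten K)\ \cong\ M\ten_BX .
\end{aligned}
\]
Therefore $X^{(n)}$ is acyclic if and only if $\Phi^n$ sends every object to
zero.

The functor $\Phi^n$ is the direct sum of the functors
$\Phi_w=\Phi_{\omega_n}\circ\cdots\circ\Phi_{\omega_1}$, where
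$w=(\omega_1,\ldots,\omega_n)$ runs through the sequences of labels. Let
$\pi_s$ and $\pi_{s-1,s}$ be the projections of $Y^{n+1}$ to its factors and to
its pairs of consecutive factors, numbered from $0$ to $n$. By flat base change
and the projection formula,
\[
\Phi_w(E)\cong\R\pi_{n*}(\pi_0^{*}E\ten K_w),\qquad
K_w=\bigotimes_{s=1}^n\pi_{s-1,s}^{*}K_{\omega_s}.
\]
Here $K_w$ is a twisted Koszul complex, and the common zeros of its sections
are the runs with labels $w$.

1. By Lemma \ref{short}, for large $n$ there is no run of length $n$. Then all
$K_w$ are acyclic, and $\Phi^n=0$.

2. Let $P_0,\ldots,P_n$ be the first $n=\tau_r$ steps of the run of Lemma
\ref{long}, and let $w$ be the sequence of their labels. Since all $t_j$ lie in
$k^{\times}$, this is the only run from $P_0$ with labels $w$. For the
skyscraper sheaf $E=\mathcal{O}_{P_0}$, the complex $\pi_0^{*}E\ten K_w$ is the
restriction of $K_w$ to $\{P_0\}\times Y^n$. This is a twisted Koszul complex
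whose sections vanish together at exactly one point. So its cohomology sheaves
are supported at this point, and the one in degree $0$ is non-zero. The functor
$\pi_{n*}$ is exact and faithful on sheaves with finite support, and has no
higher derived functors on them. Hence $\Phi_w(E)\neq0$.
\end{proof}

\begin{thm}\label{main2}
Let $k$ be any field. For every $r\geq1$ there is a $k$-algebra $\Lambda_r$
such that
\[
\dim_k\Lambda_r\leq2^{32r},\qquad 2\tau_r\leq\gl\Lambda_r<\infty .
\]
\end{thm}

\begin{proof}
Let $\Lambda_r=\Lambda(X)$, where $X$ is the complex of Definition \ref{kernel}
and $l=m+2$. The statement on the global dimension follows from Theorem
\ref{nilpotent} and Proposition \ref{complex}. By \eqref{dim}, we have
\[
\dim_k\Lambda_r\leq(2m+7)4^m+2m\cdot112^m\leq(4m+7)112^m .
\]
Since $4m+7\leq(16/7)^m$ for $m\geq4$, this is at most $256^m=2^{32r}$.
\end{proof}

For example, $\Lambda_6$ has dimension at most $2^{192}$, and its global
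dimension is finite and larger than $2^{65536}$. Put $\exp_0(n)=n$ and
$\exp_{h+1}(n)=2^{\exp_h(n)}$.

\begin{cor}\label{schofield}
For every field $k$ and every $h\geq0$, we have $s_k(n)>\exp_h(n)$ for all
sufficiently large $n$.
\end{cor}

\begin{proof}
Let $r$ be the integer with $2^{32r}\leq n<2^{32(r+1)}$. If $n$ is large, then
$r>h$ and $\tau_{r-h}\geq2^{32(r+1)}>n$. By Theorem \ref{main2}, we have
\[
s_k(n)\geq\tau_r=\exp_h(\tau_{r-h})>\exp_h(n). \qedhere
\]
\end{proof}

\begin{rem}
Corollary \ref{schofield} is only a lower bound. We do not know whether $s_k$
is bounded by a computable function. In Theorem \ref{main1} the dimension and
the global dimension grow together, and we do not know whether the quiver and a
finite global dimension together bound the dimension. We also leave open
whether $d(Q)$ can be infinite for a quiver with fewer than five vertices.
\end{rem}

\end{document}
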